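\documentclass{amsart}
\usepackage{amsthm, amssymb, amsmath}

\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\gr}{gr}

\def\AA{\mathbb{A}}
\def\CC{\mathbb{C}}
\def\FF{\mathbb{F}}
\def\GG{\mathbb{G}}
\def\PP{\mathbb{P}}
\def\QQ{\mathbb{Q}}
\def\RR{\mathbb{R}}
\def\ZZ{\mathbb{Z}}
\def\frakg{\mathfrak{g}}
\def\frakp{\mathfrak{p}}
\def\frakt{\mathfrak{t}}
\def\calA{\mathcal{A}}
\def\calO{\mathcal{O}}
\def\Grass{\mathcal{G}r}
\def\Flag{\mathcal{F}\ell}
\def\tilT{\widetilde{T}}
\def\tilW{\widetilde{W}}
\def\hv{h^{\vee}}

\swapnumbers
\theoremstyle{plain}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{cor}[subsection]{Corollary}
\newtheorem{prop}[subsection]{Proposition}
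\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{subsection}

\title{A Lefschetz Theorem\\ for Affine Springer Fibers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the inclusion of an affine Springer fiber of depth at least $k$ into the affine flag variety is $2k(\hv-1)$-connected, where $\hv$ is the dual Coxeter number. The bound is attained for every simple group. No purity, equivaluedness or regularity is assumed. We also show that the $j$-th homology of the affine Springer fiber of a semisimple element depends only on its eigenvalues up to order about $j/2$, whatever the discriminant. As applications we compute the homotopy type of the Jacobian factor of every plane branch in a stable range, and we prove congruences for orbital integrals over all nonarchimedean local fields.
\end{abstract}

\maketitle

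\section{Introduction}

\subsection{Affine Springer fibers} Let $G$ be a simple, simply-connected complex group with Lie algebra $\frakg$, and let $F=\CC((z))$. In \cite{Yun}, Yun applies the calculus of Goresky and MacPherson \cite{GM} to the affine flag variety $\Flag$ of $G$ and obtains an explicit description of its equivariant cohomology ring. The calculation rests on the paving of $\Flag$ by Schubert cells.

One would like comparable information about the {\em affine Springer fibers} $\Flag^\gamma\subset\Flag$ of Kazhdan and Lusztig \cite{KL}, the fixed loci of elements $\gamma\in\frakg(F)$. Goresky, Kottwitz and MacPherson computed their homology for unramified $\gamma$ under a purity hypothesis \cite{GKM1}, and proved purity when $\gamma$ is {\em equivalued} \cite{GKM2}. In the equivalued case the equations of $\Flag^\gamma$ in suitable parahoric orbits are transversal. In general they are not, and the method of \cite{GKM2} does not apply. The results of this note concern arbitrary $\gamma$.

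\subsection{Main results} Call $\gamma_0\in\frakg(F)$ {\em bounded} if $\Flag^{\gamma_0}$ is nonempty. Let $\gamma=z^k\gamma_0$ with $\gamma_0$ bounded and $k\geq1$, and let $\hv$ be the dual Coxeter number of $\frakg$. In theorem \ref{th:lefschetz} we show that
\begin{equation}\label{eq:main}
\Flag^\gamma\hookrightarrow\Flag\quad\textup{is $2k(\hv-1)$-connected.}
\end{equation}
The same holds in the affine Grassmannian and in all partial affine flag varieties. Thus, below degree $2k(\hv-1)$, the homotopy groups and the integral cohomology ring of $\Flag^\gamma$ are those of $\Flag$. In this range the cohomology is even, torsion free and pure, and the centralizer of $\gamma$ acts trivially on it. The theorem also compares Chow groups and Hodge numbers. In proposition \ref{p:sharp} we show that its bound is attained for every $G$ and every odd $k$.

Theorem \ref{th:commuting} is a second Lefschetz theorem, in which the ambient space is itself an affine Springer fiber. It implies a uniform form of local constancy (theorem \ref{th:uniform}): for semisimple $\gamma$, regular or not, the groups $H_j(\Flag^\gamma,\ZZ)$ with $j\leq 2k-2$ depend only on the eigenvalues of $\gamma$ modulo $z^k$.

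\subsection{Other results and applications} The affine Springer fiber of a nilpotent element of $\frakg(F)$ is weakly homotopy equivalent to $\Flag$ (corollary \ref{c:nilpotent}). The description of equivariant cohomology in \cite{Yun} carries over to $\Flag^\gamma$ in the range (\ref{eq:main}), with no assumption of equivariant formality (corollary \ref{c:equivariant}).

Let $J$ be the Jacobian factor of any plane branch of multiplicity $n$ and first characteristic exponent $m/n$. We show in theorem \ref{th:branch} that
\begin{equation*}
J\to\Omega\SU(n)\quad\textup{is $\bigl(2(m-\lceil m/n\rceil)+1\bigr)$-connected.}
\end{equation*}
Theorem \ref{th:orbital} is an arithmetic form of (\ref{eq:main}). Over a local field with residue field $\FF_q$ of any characteristic, it determines the orbital integral of the characteristic function of $\frakg(\calO)$ at an elliptic element $z^k\gamma_0$ modulo $q^{k(\hv-1)}$.

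We do not compute the homology of $\Flag^\gamma$ beyond the stated ranges.

\subsection{Earlier work} For topologically nilpotent regular semisimple $\gamma$, the connectedness of $\Flag^\gamma$ is proved in \cite{KL} by means of chains of lines. Our proof of simple connectivity refines that argument. The top cohomology is studied in \cite{Tsai} and \cite{Yun2}. Ng\^o proves local constancy of the whole fiber (\cite{Ngo}, proposition 3.5.1), with a precision that depends on the regular semisimple element. For branches with one Puiseux pair, the low Betti numbers of $J$ can be read off from the pavings of Lusztig--Smelt \cite{LS} and Piontkowski \cite{Pi}; the latter also treats three families with two pairs. The cohomology ring in the quasi-homogeneous case is studied in \cite{OY}.

Our method of filtering the equations of a Schubert cell by Moy--Prasad subgroups comes from \cite{GKM2}. The new point is a lower bound on the number of free variables which needs no transversality. The number $2(\hv-1)$ is the dimension of the minimal nilpotent orbit. In the Shalika germ expansion of an elliptic $p$-adic orbital integral, the zero orbit contributes a constant \cite{Rog}, and the other orbits contribute terms that are homogeneous of degree half their dimension (see \cite{DeB} for the range of validity when $p$ is large). Statement (\ref{eq:main}) is a topological counterpart of this fact. We do not use germs in the proofs.

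\subsection{Notations and conventions} Except in section \ref{ss:localfields} and theorem \ref{th:orbital}, we work with reduced (ind-)varieties over $\CC$ in the classical topology. Homotopy, homology and Chow groups of an ind-projective variety are the direct limits of those of its projective subvarieties. An inclusion $A\subset X$ of connected spaces is {\em $c$-connected} if $\pi_j(A)\to\pi_j(X)$ is bijective for $j<c$ and surjective for $j=c$. Simply connected spaces are understood to be connected.

When the coefficients of $H^*_c$ are not specified, they may be any field. For projective varieties $A\subset X$, the vanishing of $H^j_c(X-A)$ for $j\leq c$ implies that $H_j(X,A;\ZZ)=0$ for $j\leq c$. If $A$ and $X$ are simply connected, the inclusion is then $c$-connected by the relative Hurewicz theorem.

\section{Fixed loci and their fundamental groups}\label{s:pi1}

\subsection{Notations concerning the loop group} Let $\calO=\CC[[z]]$. Fix a maximal torus $T\subset G$ with Lie algebra $\frakt$ and root system $\Phi$. Let $\calA=X_\bullet(T)\otimes\RR$, and let $\tilW$ be the affine Weyl group acting on $\calA$.

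Let $\Psi$ be the set of affine functions $a=\bar a+n$ on $\calA$ with $\bar a\in\Phi\cup\{0\}$ and $n\in\ZZ$. Put $\frakg_a=z^n\frakg_{\bar a}$, where $\frakg_0=\frakt$. We call $a$ {\em real} if $\bar a\neq0$, and in this case we choose a basis vector $E_a$ of $\frakg_a$. For $x\in\calA$ and $r\in\RR$ we have the Moy--Prasad lattices \cite{MP}
\begin{equation*}
\frakg_{x,r}=\prod_{a(x)\geq r}\frakg_a,\qquad \frakg_{x,r+}=\prod_{a(x)>r}\frakg_a,\qquad [\frakg_{x,r},\frakg_{x,s}]\subset\frakg_{x,r+s}.
\end{equation*}
Let $P_x\subset G(F)$ be the parahoric subgroup with Lie algebra $\frakp_x=\frakg_{x,0}$. It is an Iwahori subgroup when $x$ lies in an open alcove.

For $y\in\calA$ and $\gamma\in\frakg(F)$ put
\begin{equation*}
\Flag_y=G(F)/P_y,\qquad \Flag_y^\gamma=\{gP_y\mid\Ad(g^{-1})\gamma\in\frakp_y\}.
\end{equation*}
We write $\Flag$ for $\Flag_y$ when $P_y$ is an Iwahori subgroup, and $\Grass$ when $y=0$. For a subset $\Gamma\subset\frakg(F)$, let $\Flag_y^\Gamma=\bigcap_{\gamma\in\Gamma}\Flag_y^\gamma$.

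An element is bounded exactly when it lies in an Iwahori subalgebra. By \cite{KL}, a regular semisimple element is bounded if and only if the eigenvalues of its adjoint action have nonnegative valuations. We call $\gamma$ {\em topologically nilpotent} if $(\ad\gamma)^n\to0$ as $n\to\infty$. All elements of $\frakg_{x,0+}$ are topologically nilpotent.

\subsection{Equations in a Schubert cell}\label{ss:equations} Let $x$ lie in an open alcove and let $I=P_x$. The $I$-orbits $C_v$ on $\Flag_y$ are indexed by the points $v\in\tilW y$. The orbit $C_v$ contains a $T$-fixed point $p_v$ with stabilizer $P_v$. By a {\em Schubert set} we mean a nonempty closed union of finitely many $I$-orbits. The set of {\em inversions} of $v$ is
\begin{equation*}
N(v)=\{a\in\Psi\mid a(x)>0>a(v)\}.
\end{equation*}
It is a finite set of real elements. For $c\in\AA^{N(v)}$ put $g(c)=\prod_{a\in N(v)}\exp(c_aE_a)$, with the factors ordered so that $a(x)$ weakly increases from left to right. The map $c\mapsto g(c)p_v$ is an isomorphism $\AA^{N(v)}\cong C_v$ (see \cite{Ku}, chapters 6 and 7).

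Suppose that $\gamma\in\frakg_{x,d}$ with $d>0$. Since $I$ preserves $\frakg_{x,d}$, the intersection $C_v\cap\Flag_y^\gamma$ is the zero set of the polynomial map
\begin{equation}\label{eq:equations}
c\mapsto\Ad(g(c)^{-1})\gamma\in\frakg_{x,d}/(\frakg_{x,d}\cap\frakp_v)=\bigoplus_{a\in N(v),\ a(x)\geq d}\frakg_a.
\end{equation}
If $\beta\in N(v)$ is an inversion for which $\beta(x)$ is maximal, then
\begin{equation}\label{eq:top}
\frakg_{x,\beta(x)+}\subset\frakp_v.
\end{equation}

\begin{prop}\label{p:pi1}
Let $\Gamma\subset\frakg(F)$ be a set of commuting topologically nilpotent elements. Then $\Flag_y^\Gamma$ is either empty or simply connected.
\end{prop}
\begin{proof}
First consider $X=\Flag^\Gamma\subset G(F)/I$. If it is nonempty, we may conjugate so that $\Gamma\subset\Lie I$. We show that $X\cap Y$ is simply connected for every Schubert set $Y$, by induction on the number of cells of $Y$. This is clear if $Y$ is a point.

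Otherwise let $C=IwI/I$ be a cell of maximal dimension in $Y$, and let $Y'=Y-C$. Choose a simple reflection $s$ with $ws<w$, and put $C'=IwsI/I\subset Y'$. Let $\pi$ be the $\PP^1$-fibration of $\Flag$ attached to $s$. We call its fibers lines. A line that meets $C$ consists of an affine line in $C$ and one point of $C'$, and $\pi$ restricts to an $I$-equivariant isomorphism $C'\cong\pi(C)$.

Let $p\in X\cap C$, and let $p'\in C'$ lie on the same line. The vector field of $\gamma\in\Gamma$ vanishes at $\pi(p)$, hence at $p'$. On the line it is given by a nilpotent element of $\mathfrak{sl}_2$, and it has two zeros. It therefore vanishes on the line. Thus $X$ contains every line that meets $X\cap C$.

Let $B^\circ\subset C'$ be the closed subset of points whose line lies in $X$, and let $B$ be its closure in $Y'$. Let $E\to B$ be the $\PP^1$-bundle of lines through the points of $B$. Let $A\subset E$ be the union of the tautological section and the fibers over $B-B^\circ$. The natural map $E\to X\cap Y$ sends $A$ into $Y'$, and sends $E-A$ bijectively onto $X\cap C$. Hence $X\cap Y$ is obtained by gluing $E$ to $X\cap Y'$ along $A$. After triangulating the pair $(B,B-B^\circ)$, we see that $E$ is obtained from $A$ by attaching products of a simplex and a $2$-cell. Attaching cells of dimension at least two preserves simple connectivity. This completes the induction.

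Now let $y$ be arbitrary, choose $I\subset P_y$, and consider $q:\Flag^\Gamma\to\Flag_y^\Gamma$. A fiber of $q$ is the variety of Borel subalgebras of a reductive Lie algebra that contain a given set of commuting elements, so it is nonempty. If we translate one of its points to the base point, the fiber becomes the intersection of the fixed locus with the Schubert set $P_y/I$. It is therefore connected by the first part.

If $\Flag_y^\Gamma$ is nonempty, we may now assume again that $\Gamma\subset\Lie I$. For a Schubert set $Y\subset\Flag_y$, the space $q^{-1}(Y\cap\Flag_y^\Gamma)$ is simply connected by the first part. So the pull-back of any covering of $Y\cap\Flag_y^\Gamma$ has a section. This section descends, because $q$ is a proper surjection with connected fibers. Hence $Y\cap\Flag_y^\Gamma$ is simply connected, and we pass to the limit over $Y$.
\end{proof}

\section{The Lefschetz theorem}\label{s:lefschetz}

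\subsection{Near and far cells}\label{ss:nearfar} Fix an integer $k\geq1$ and an element $\gamma=z^k\gamma_0$ with $\gamma_0$ bounded. Put
\begin{equation*}
e=k(\hv-1),\qquad X=\Flag_y^\gamma.
\end{equation*}
Choose $x\in\calA$ such that $\alpha(x)$ is irrational for every nonzero $\alpha$ in the root lattice, and let $I=P_x$. After conjugating $\gamma$ we may assume that
\begin{equation*}
\gamma\in z^k\Lie I=\frakg_{x,k}.
\end{equation*}
We call the cell $C_v$ {\em near} if $a(x)<k$ for all $a\in N(v)$, and {\em far} otherwise. The union of the near cells is the common fixed locus of the elements of $\frakg_{x,k}$. It is closed and contained in $X$.

\begin{theorem}\label{th:cells}
Let $C_v$ be a far cell. Then
\begin{enumerate}
\item $\dim C_v>e$;
\item $X\cap C_v$ has a finite filtration by closed subvarieties such that each successive difference is the product of $\AA^e$ and a variety.
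\end{enumerate}
\end{theorem}

The proof is given in section \ref{s:proof}. We first deduce the main result.

\begin{theorem}\label{th:lefschetz}
Let $\gamma=z^k\gamma_0$, where $k\geq 1$ and $\gamma_0\in\frakg(F)$ is bounded, and let $e=k(\hv-1)$. Let $X=\Flag_y^\gamma$ for any $y\in\calA$.
\begin{enumerate}
\item The inclusion $X\hookrightarrow\Flag_y$ is $2e$-connected. In particular, $H_j(X,\ZZ)\to H_j(\Flag_y,\ZZ)$ is bijective for $j<2e$ and surjective for $j=2e$.
\item The map $\CH_i(X)\to\CH_i(\Flag_y)$ is bijective for $i<e$.
\item Suppose that $X$ is of finite type. Then restriction induces an isomorphism $\gr^pH^j(\Flag_y,\CC)\cong\gr^pH^j(X,\CC)$ on the graded pieces of the Hodge filtration, for all $p<e$ and all $j$.
\end{enumerate}
\end{theorem}
\begin{proof}
(1) Let $C$ be a far cell. By theorem \ref{th:cells}, $H^j_c(X\cap C)=0$ for $j<2e$, and $H^j_c(C)=0$ for $j\leq2e$. The exact sequence
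\begin{equation}\label{eq:les}
H^{j-1}_c(X\cap C)\to H^j_c(C-X)\to H^j_c(C)
\end{equation}
shows that $H^j_c(C-X)=0$ for $j\leq 2e$. For a Schubert set $Y$, the variety $Y-X$ is filtered by such pieces. Hence $H_j(Y,Y\cap X;\ZZ)=0$ for $j\leq2e$, and in the limit $H_j(\Flag_y,X;\ZZ)=0$ for $j\leq 2e$. Both $X$ and $\Flag_y=\Flag_y^{\{0\}}$ are simply connected by proposition \ref{p:pi1}, so the Hurewicz theorem applies.

(2) Let $Y$ be a Schubert set and let $Y_0$ be the union of its near cells. For $i<e$ we have $\CH_i(\AA^e\times S)=0$ for every variety $S$. By theorem \ref{th:cells}(2) and the localization sequence, the first map in
\begin{equation*}
\CH_i(Y_0)\to\CH_i(Y\cap X)\to\CH_i(Y)
\end{equation*}
is surjective. The composite is bijective, because by theorem \ref{th:cells}(1) both groups are free on the same set of $i$-dimensional cells. So the second map is bijective.

(3) For $p<e$ we have $\gr^pH^*_c(\AA^e\times S,\CC)=0$. Since $\gr^p$ is an exact functor on mixed Hodge structures, (\ref{eq:les}) gives $\gr^pH^*_c(Y-X,\CC)=0$. Now take $Y$ large enough to contain $X$ and all cells of dimension at most $j$.
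\end{proof}

\begin{cor}\label{c:nilpotent}
If $\gamma\in\frakg(F)$ is nilpotent, then $\Flag_y^\gamma\hookrightarrow\Flag_y$ is a weak homotopy equivalence.
\end{cor}
\begin{proof}
By the Jacobson--Morozov theorem over $F$, the element $\gamma$ is $G(F)$-conjugate to $z^{2j}\gamma$ for every $j$. Hence it is conjugate into $z^k\Lie I$ for every $k$.
\end{proof}

\begin{prop}\label{p:sharp}
Let $k$ be odd, let $s\in\frakt$ be regular, and let $X=\Grass^{z^ks}$. Then $H_{2e}(X,\QQ)\to H_{2e}(\Grass,\QQ)$ is not injective. Hence the inclusion is not $(2e+1)$-connected.
\end{prop}
\begin{proof}
We use rational coefficients. Let $\theta$ be the highest root, let $(-|-)$ be the Killing form, and put $\lambda=\frac{k+1}{2}\check\theta$. Let $\Grass_\lambda$ be the $G(\calO)$-orbit of $z^\lambda$. It has dimension $(k+1)(\hv-1)$. Let $Q\subset\PP(\frakg)$ be the projectivized minimal nilpotent orbit, of dimension $t=2\hv-3$ (see \cite{Wang}). The map
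\begin{equation*}
\Grass_\lambda\to Q,\qquad gz^\lambda\mapsto[\Ad(g(0))E_{-\theta}]\qquad(g\in G(\calO))
\end{equation*}
is an affine space bundle. Its rank $b$ satisfies $2b+t-1=2e$.

We have $\langle\theta,\lambda\rangle=k+1$, and $\langle\alpha,\lambda\rangle\leq k$ for all other roots. So $gz^\lambda$ lies in $X$ if and only if the $\theta$-component of $\Ad(g(0)^{-1})s$ is zero. In other words, $Z=X\cap\Grass_\lambda$ is the preimage of the hyperplane section
\begin{equation*}
H=\{[\xi]\in Q\mid(s|\xi)=0\}.
\end{equation*}
A singular point $[\xi]$ of this section would satisfy $[s,\xi]=0$, so $H$ is smooth. It contains all $T$-fixed points of $Q$, so $H$ and $Q$ have the same Euler characteristic. Since $t$ is odd, the Lefschetz hyperplane theorem and Poincar\'e duality give
\begin{equation*}
\dim H_{t-1}(H)=\dim H_{t-1}(Q)+\dim H_{t+1}(Q)>\dim H_{t-1}(Q).
\end{equation*}
Therefore the map $H^{BM}_{2e}(Z)\to H^{BM}_{2e}(\Grass_\lambda)$ on Borel--Moore homology is not injective.

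Let $Y$ be the closure of $\Grass_\lambda$ and let $\partial Y=Y-\Grass_\lambda$. For a dominant coweight $\mu<\lambda$ we have $(\mu|\lambda-\mu)\geq0$, and so $(\lambda|\lambda-\mu)>0$. This means that $\langle\theta,\mu\rangle\leq k$. Hence $\partial Y\subset X$.

By \cite{GKM2}, the intersection of $X$ with any $G(\calO)$-orbit is empty or an iterated affine space bundle over a smooth Hessenberg variety of $s$. Such a variety is projective, and $T$ acts on it with finitely many fixed points. So none of these intersections has odd Borel--Moore homology. It follows that $H_{2e}(Y\cap X)\to H_{2e}(X)$ is injective, and that the sequence
\begin{equation*}
0\to H_{2e}(\partial Y)\to H_{2e}(Y\cap X)\to H^{BM}_{2e}(Z)\to0
\end{equation*}
is exact. It maps to the corresponding sequence for $Y$, by the identity on the first term. By the snake lemma, $H_{2e}(Y\cap X)\to H_{2e}(Y)$ has a nonzero kernel. This proves the proposition.
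\end{proof}

\section{Commuting elements and uniform local constancy}\label{s:commuting}

In this section the ambient space $\Flag_y$ is replaced by an arbitrary affine Springer fiber.

\begin{theorem}\label{th:commuting}
Let $\gamma,\delta\in\frakg(F)$ commute, and suppose that $z^{-k}\delta$ is bounded for some $k\geq1$. Then
\begin{equation*}
H_j(\Flag_y^\gamma,\ \Flag_y^\gamma\cap\Flag_y^\delta;\ZZ)=0\quad\textup{for }j\leq2k-1.
\end{equation*}
If $\gamma$ is bounded and topologically nilpotent, then $\Flag_y^\gamma\cap\Flag_y^\delta\hookrightarrow\Flag_y^\gamma$ is $(2k-1)$-connected.
\end{theorem}
\begin{proof}
We may assume that $\delta_0=z^{-k}\delta$ lies in $\Lie I$. Let $Y$ be a Schubert set, and put $V=(Y\cap\Flag_y^\gamma)-\Flag_y^\delta$. The subgroup
\begin{equation*}
U=\{\exp(f\delta_0)\mid f\in z\calO\}\subset I
\end{equation*}
fixes $\gamma$ and $\delta$. It therefore acts on $V$, through a finite-dimensional vector group.

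The stabilizer of $gP_y\in V$ corresponds to the set of $f\in z\calO$ with $f\delta_0\in\Ad(g)\frakp_y$. This set is an ideal of $\calO$ that does not contain $z^k$, so it lies in $z^{k+1}\calO$. Thus every $U$-orbit in $V$ is an affine space of dimension at least $k$.

By Rosenlicht's theorem \cite{Ros}, a dense $U$-stable open subset $V'\subset V$ admits a morphism whose fibers are the orbits. The Leray spectral sequence with compact supports gives $H^j_c(V')=0$ for $j<2k$. Repeating the argument for $V-V'$, we find by noetherian induction that $H^j_c(V)=0$ for $j<2k$. The first assertion follows on passing to the limit over $Y$.

The case $j=0$ shows that $\Flag_y^\gamma\cap\Flag_y^\delta$ is nonempty if $\Flag_y^\gamma$ is. The second assertion now follows from proposition \ref{p:pi1}, applied to $\{\gamma\}$ and to $\{\gamma,\delta\}$.
\end{proof}

\subsection{Eigenvalues} Let $\overline F=\bigcup_n\CC((z^{1/n}))$. A semisimple element $\gamma\in\frakg(F)$ is $G(\overline F)$-conjugate to a Puiseux series $\sum_rt_rz^r$ with $t_r\in\frakt$, unique up to the Weyl group. We say that $\gamma$ and $\gamma'$ {\em have the same eigenvalues modulo $z^k$} if their series can be chosen to have the same terms for $r<k$.

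\begin{theorem}\label{th:uniform}
Let $\gamma,\gamma'\in\frakg(F)$ be semisimple elements with the same eigenvalues modulo $z^k$, where $k\geq1$ is an integer. Then
\begin{equation*}
H_j(\Flag_y^\gamma,\ZZ)\cong H_j(\Flag_y^{\gamma'},\ZZ)\quad\textup{for }j\leq2k-2.
\end{equation*}
If $\gamma$ is bounded and topologically nilpotent, then the two fibers have the same homotopy $(2k-2)$-type.
\end{theorem}
\begin{proof}
Choose a maximal $F$-torus $S$ with $\gamma\in(\Lie S)(F)$. Conjugation over $\overline F$ identifies $(\Lie S)(F)$ with the invariants in $\frakt\otimes\overline F$ of a Galois action twisted by the Weyl group. This action preserves each subspace $\frakt z^r$. Splitting the series of $\gamma$ into its terms with $r<k$ and those with $r\geq k$ therefore gives a decomposition
\begin{equation*}
\gamma=\gamma_{<k}+\delta\quad\textup{in }(\Lie S)(F).
\end{equation*}

We check that $\delta_0=z^{-k}\delta$ is bounded. Choose a bounded regular element $\eta\in(\Lie S)(F)$. For large $N$, the element $\delta_0+z^N\eta$ is regular with integral eigenvalues, hence bounded. By the case $j=0$ of theorem \ref{th:commuting}, it has a common fixed point with $z^N\eta$ in $\Flag$. This point is fixed by $\delta_0$.

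We may now apply theorem \ref{th:commuting} to both inclusions in
\begin{equation*}
\Flag_y^\gamma\ \supset\ \Flag_y^\gamma\cap\Flag_y^\delta=\Flag_y^{\gamma_{<k}}\cap\Flag_y^\delta\ \subset\ \Flag_y^{\gamma_{<k}},
\end{equation*}
and to the corresponding inclusions for $\gamma'$. If $\gamma$ is topologically nilpotent, so are $\gamma_{<k}$, $\gamma'_{<k}$ and $\gamma'$.

It remains to see that $\gamma_{<k}$ and $\gamma'_{<k}$ are $G(F)$-conjugate. They are conjugate over $\overline F$. The centralizer $L$ of $\gamma_{<k}$ is connected, so $H^1(F,L)$ is trivial by Steinberg's theorem (\cite{St}, theorem 1.9). This completes the proof.
\end{proof}

\section{Proof of theorem \ref{th:cells}}\label{s:proof}

We keep the notations of section \ref{ss:nearfar}. We will show that the equations (\ref{eq:equations}) are linear in the variables $c_a$ with $a(x)$ large, and then count these variables. The count uses the following lemma.

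\begin{lemma}\label{lem:window}
Let $\beta\in N(v)$ and suppose that $D=\beta(x)\geq k$. Then at least $e$ inversions $a\in N(v)$ satisfy
\begin{equation}\label{eq:window}
\frac{D-k}{2}<a(x)<\frac{D+k}{2}.
\end{equation}
\end{lemma}
\begin{proof}
Put
\begin{equation*}
\Sigma=\{\alpha\in\Phi\cup\{0\}\mid\bar\beta-\alpha\in\Phi\cup\{0\}\}.
\end{equation*}
The map $\ad E_{-\bar\beta}:\frakg_\alpha\to\frakg_{\alpha-\bar\beta}$ has rank one for $\alpha\in\Sigma$, and is zero for the other $\alpha\in\Phi\cup\{0\}$. Hence $\#\Sigma$ is the dimension of the adjoint orbit of $E_{-\bar\beta}$. Every nonzero nilpotent orbit has dimension at least $2\hv-2$ by \cite{Wang}. So $\#\Sigma\geq2\hv-2$.

Let $\Omega$ be the set of $a\in\Psi$ that satisfy (\ref{eq:window}) and have $\bar a\in\Sigma$. For $\alpha\in\Sigma$ we have $2\alpha\neq\bar\beta$, so $(2\alpha-\bar\beta)(x)$ is irrational. Thus none of the numbers $\alpha(x)+n$ with $n\in\ZZ$ is an endpoint of the interval (\ref{eq:window}). Since the interval has length $k$, it contains exactly $k$ of them. Therefore
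\begin{equation*}
\#\Omega=k\cdot\#\Sigma\geq2e.
\end{equation*}

The map $a\mapsto\beta-a$ is an involution of $\Omega$ without fixed points. All elements of $\Omega$ are positive at $x$, because $D\geq k$. Finally,
\begin{equation*}
a(v)+(\beta-a)(v)=\beta(v)<0,
\end{equation*}
so at least one member of each pair $\{a,\beta-a\}$ is negative at $v$.
\end{proof}

\subsection{Proof of theorem \ref{th:cells}}\label{ss:proofcells}
\begin{proof}
Choose $\beta\in N(v)$ with $D=\beta(x)$ maximal. Since $C_v$ is far, $D\geq k$. The inversion $\beta$ does not satisfy (\ref{eq:window}), so lemma \ref{lem:window} gives $\#N(v)\geq e+1$. This proves (1).

For (2), put
\begin{equation*}
N''=\Bigl\{a\in N(v)\Bigm|a(x)>\frac{D-k}{2}\Bigr\},\qquad M=\Bigl\{a\in N(v)\Bigm|a(x)>\frac{D+k}{2}\Bigr\},
\end{equation*}
and $N'=N(v)-N''$. By lemma \ref{lem:window},
\begin{equation}\label{eq:count}
\#N''-\#M\geq e.
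\end{equation}
Write $c=(c',c'')\in\AA^{N'}\times\AA^{N''}$. By our ordering of the factors, $g(c)=g(c')g(c'')$. Put $\xi(c')=\Ad(g(c')^{-1})\gamma\in\frakg_{x,k}$.

For $a,b\in N''$ we have $a(x)+b(x)+k>D$. Hence every term of degree at least two in $c''$ in the expansion of $\Ad(g(c'')^{-1})\xi(c')$ lies in $\frakg_{x,D+}$, and so in $\frakp_v$ by (\ref{eq:top}). The equations (\ref{eq:equations}) therefore take the form
\begin{equation}\label{eq:linear}
\sum_{a\in N''}c_a\,[E_a,\xi(c')]\equiv\xi(c')\pmod{\frakp_v}.
\end{equation}
This is a linear system in $c''$ whose coefficients are polynomials in $c'$.

The vectors $[E_a,\xi(c')]$ lie in $\frakg_{x,\frac{D+k}{2}+}$, whose image modulo $\frakp_v$ has dimension $\#M$. So the system has rank at most $\#M$ for every $c'$. By (\ref{eq:count}), its solution set is empty or an affine space of dimension at least $e$.

Filter $\AA^{N'}$ by closed subvarieties so that on each successive difference $S$ the ranks of the system and of its augmented matrix are constant, and one fixed minor realizing the rank of the system is invertible. By Cramer's rule, the part of $X\cap C_v$ over $S$ is empty or isomorphic to $\AA^{e'}\times S$ with $e'\geq e$. This proves (2).
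\end{proof}

\section{Applications to equivariant cohomology and orbital integrals}\label{s:applications}

\subsection{Equivariant cohomology} Let $\tilT=\GG_m^{rot}\times T$ act on $\Flag$ by loop rotation and left translation. Equivariant cohomology is taken with complex coefficients, and $\widehat H^*$ denotes the subalgebra generated in degree two. It is shown in \cite{Yun} that $\Spec\widehat H^*_{\tilT}(\Flag)$ is the quadric cone
\begin{equation}\label{eq:cone}
\{(u,\xi,\eta,v)\in\AA^1\times\frakt\times\frakt\times\AA^1\mid|\xi|^2-|\eta|^2=2uv\},
\end{equation}
and a presentation of the whole ring $H^*_{\tilT}(\Flag)$ is given there.

\begin{cor}\label{c:equivariant}
Let $\gamma$ and $e$ be as in theorem \ref{th:lefschetz}, and let $S\subset\tilT$ be a subtorus preserving $\Flag^\gamma$.
\begin{enumerate}
\item The restriction $H^j_S(\Flag)\to H^j_S(\Flag^\gamma)$ is bijective for $j<2e$.
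\item Suppose that $\gamma\in z^k\frakt(\calO)$, $S\supset T$ and $e\geq2$. Then $\widehat H^*_S(\Flag)\cong\widehat H^*_S(\Flag^\gamma)$ in all degrees. In particular, for every $\gamma\in z^k\frakt$, the scheme $\Spec\widehat H^*_{\tilT}(\Flag^\gamma)$ is the cone (\ref{eq:cone}).
\end{enumerate}
\end{cor}
\begin{proof}
(1) follows from theorem \ref{th:lefschetz}(1) and the Serre spectral sequence for the Borel construction of the pair $(\Flag,\Flag^\gamma)$. In (2), the restriction is surjective by (1). It is injective because $\Flag^\gamma$ contains all $T$-fixed points of $\Flag$, and a class in $H^*_S(\Flag)$ is determined by its restrictions to these points.
\end{proof}

\subsection{Local fields}\label{ss:localfields} For the next theorem, let $F$ be any nonarchimedean local field, with ring of integers $\calO$, uniformizer $z$ and residue field $\FF_q$ of characteristic $p$. Let $G$ be split, simple and simply-connected over $\calO$, with exponents $d_1,\cdots,d_r$.

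We use the Moy--Prasad lattices $\frakg_{x,r}$ and subgroups $G_{x,s+}$ for $s\geq0$ (see \cite{MP}). Choose $x$ and $I=P_x$ as in section \ref{ss:nearfar}. The group $G_{x,s+}$ is normal in $I$, and
\begin{equation}\label{eq:MP}
\Ad(h)\xi-\xi\in\frakg_{x,(r+s)+}\quad\textup{for }h\in G_{x,s+},\ \xi\in\frakg_{x,r}.
\end{equation}
The $I$-orbit $C_v$ is now a set of $q^{\#N(v)}$ elements. Give $G(\calO)$ volume one, and consider the orbital integral
\begin{equation*}
O_\gamma=\int_{G(F)}\mathbf 1_{\frakg(\calO)}(\Ad(g^{-1})\gamma)\,dg=\#\Grass^\gamma.
\end{equation*}
It is finite when $\gamma$ is elliptic regular semisimple.

\begin{theorem}\label{th:orbital}
Let $\gamma\in z^k\Lie I$ with $k\geq1$, and suppose that $O_\gamma$ is finite. Then
\begin{equation*}
O_\gamma\equiv\prod_{i=1}^r\frac{1}{1-q^{d_i}}\pmod{q^{k(\hv-1)}}.
\end{equation*}
\end{theorem}
\begin{proof}
By Bott's formula \cite{Bott}, the right side equals $\sum_v\#C_v$, where the sum runs over the cells of $\Grass$ and converges in $\ZZ_p$. The near cells lie in $\Grass^\gamma$. Lemma \ref{lem:window} concerns only the root system, so $q^e$ divides $\#C_v$ for every far cell. It remains to show that $q^e$ divides $\#(C_v\cap\Grass^\gamma)$ for such a cell.

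Define $D$, $N''$ and $M$ as in section \ref{ss:proofcells}. Put $s=(D-k)/2$ and $K=G_{x,s+}$. Consider a $K$-orbit in $C_v$ containing a point $gp_v\in\Grass^\gamma$, where $g\in I$. The orbit is $gKp_v$, and $\xi=\Ad(g^{-1})\gamma$ lies in $\frakg_{x,k}\cap\frakp_v$. Define
\begin{equation*}
\phi:K\to\frakg_{x,(s+k)+}/(\frakg_{x,(s+k)+}\cap\frakp_v),\qquad\phi(h)=\Ad(h)\xi-\xi.
\end{equation*}
Since $2s+k=D$, it follows from (\ref{eq:MP}) and (\ref{eq:top}) that $\phi$ is a group homomorphism. It is trivial on $K\cap P_v$, and $ghp_v\in\Grass^\gamma$ if and only if $\phi(h)=0$. So the number of points of $\Grass^\gamma$ in the orbit is
\begin{equation*}
[K:K\cap P_v]/\#\phi(K)=q^{\#N''}/\#\phi(K).
\end{equation*}
The target of $\phi$ has order $q^{\#M}$. By (\ref{eq:count}), the number of points is divisible by $q^e$.
\end{proof}

\section{Application to plane curve singularities}\label{s:branch}

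We return to $F=\CC((z))$. For plane branches we can take the fractional part of the depth into account. The argument counts equations instead of solving them.

\begin{lemma}\label{lem:affine}
Let $Z\subset\AA^\ell$ be the zero set of $r\geq1$ polynomials that are invariant under translation by a linear subspace of dimension $f$. Then $H^j_c(\AA^\ell-Z)=0$ for $j\leq\ell-r+f$.
\end{lemma}
\begin{proof}
We have $\AA^\ell-Z\cong\AA^f\times U$, where $U$ is a union of $r$ affine open subsets of $\AA^{\ell-f}$. A smooth affine variety has no cohomology above its complex dimension \cite{AF}. By the Mayer--Vietoris sequence, $H^i(U)=0$ for $i\geq\ell-f+r$. Now apply Poincar\'e duality to $\AA^\ell-Z$.
\end{proof}

\subsection{Jacobian factors} Let $R$ be the complete local ring of a plane branch of multiplicity $n\geq2$. Write $R=\calO[\gamma]\subset\CC[[u]]$ with $z=u^n$. We may delete from $\gamma$ all terms $u^i$ with $n\mid i$. Then $\gamma$ has trace zero over $F$, and its order $m$ in $u$ is not divisible by $n$. The number $m/n$ is the first characteristic exponent of the branch.

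The {\em Jacobian factor} $J$ is the variety of fractional $R$-ideals in $\CC((u))$ of a fixed index. It is the affine Springer fiber $\Grass^\gamma$ for $G=\SL_n$, where $\gamma$ acts on $\CC((u))\cong F^n$ by multiplication. It is homeomorphic to the compactified Jacobian of a rational curve having this branch as its only singularity (see \cite{Bea}, \cite{Lau}). Recall that $\Grass$ is homotopy equivalent to $\Omega\SU(n)$ (see \cite{PS}, chapter 8).

\begin{theorem}\label{th:branch}
Let $b=m-\lceil m/n\rceil$. The inclusion $J\hookrightarrow\Grass\simeq\Omega\SU(n)$ is $(2b+1)$-connected. In particular, for $0\leq i\leq b$ the group $H_{2i}(J,\ZZ)$ is free, with rank equal to the number of partitions of $i$ into parts smaller than $n$, and $H_{2i-1}(J,\ZZ)=0$.
\end{theorem}
\begin{proof}
Take for $T$ the diagonal torus in the basis $1,u,\cdots,u^{n-1}$. A point $v\in\calA$ is a function $v:\ZZ\to\RR$ with $v(i+n)=v(i)+1$, up to an additive constant. A pair of integers $(i,j)$ defines the element $v\mapsto v(j)-v(i)$ of $\Psi$, and $(i,j)=(i+n,j+n)$. This element is real when $i\not\equiv j\bmod n$, and its root vector then sends $u^i$ to $u^j$. We call $j-i$ the {\em height} of $(i,j)$.

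Let $x(i)=i/n$. This point lies in an open alcove and $\gamma\in\frakg_{x,m/n}$, so section \ref{ss:equations} applies. The inversions of $v$ are the pairs with $i<j$ and $v(i)>v(j)$. The cell $C_v$ has one coordinate for each of its $\ell$ inversions. By (\ref{eq:equations}), $J\cap C_v$ is defined by $r$ equations, one for each inversion of height at least $m$. By proposition \ref{p:pi1}, it suffices to show that
\begin{equation}\label{eq:goal}
H^h_c(C_v-J)=0\quad\textup{for }h\leq2b+1
\end{equation}
whenever $r\geq1$. We will repeatedly use the following observation: if $(i,j)$ is an inversion and $i\leq l\leq j$, then $(i,l)$ or $(l,j)$ is an inversion.

Suppose first that there is an inversion $(i,i+m)$. The corresponding equation says that the coefficient of $u^m$ in $\gamma$ is zero, so $J\cap C_v$ is empty. There are $b$ integers $t$ with $0<t<m$ and $n\nmid t$. Each gives an inversion $(i,i+t)$ or $(i+t,i+m)$, and these inversions are distinct. Together with $(i,i+m)$ they show that $\ell\geq b+1$, which proves (\ref{eq:goal}).

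From now on assume that no inversion has height $m$. Let $\beta=(i,j)$ be an inversion of maximal height $D$. Then $D>m$. Let $f_0$ be the number of inversions of height greater than $D-m$. By (\ref{eq:top}), their coordinates do not occur in the equations. Consider the following elements $a\in\Psi$:
\begin{equation*}
(i,i+t)\quad(0\leq t<m),\qquad\quad(j-t,j)\quad(0\leq t<m,\ \ t\not\equiv0,D\bmod n).
\end{equation*}
They are distinct, and there are at least $m+(m-2\lceil m/n\rceil)=2b$ of them. For each of them, either $a$ is an inversion of height less than $m$, or $\beta-a$ is an inversion of height greater than $D-m$. There are $\ell-r$ inversions of height less than $m$, so
\begin{equation}\label{eq:2b}
\ell-r+f_0\geq2b.
\end{equation}
Every inversion used in this count has the form $(i,l)$ or $(l,j)$. In view of lemma \ref{lem:affine}, we need to gain one more.

If there is a second inversion of height $D$, it has neither of these forms. The inequality (\ref{eq:2b}) is then strict, and (\ref{eq:goal}) follows.

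Otherwise there is exactly one equation of height $D$. Since $(i,i+m)$ and $(j-m,j)$ are not inversions, $(i+m,j)$ and $(i,j-m)$ are inversions. They have height $D-m$, and they are distinct because $n\nmid m$. Let $\gamma_m$ be the leading term of $\gamma$. Modulo terms of height greater than $D$, a coordinate $c_a$ of height $D-m$ enters (\ref{eq:equations}) only through the term $-c_a[E_a,\gamma_m]$. So these two coordinates occur in at most one equation, linearly and with constant coefficients. Hence all the equations are invariant under translation along a line in the corresponding coordinate plane. Lemma \ref{lem:affine} now applies with $f=f_0+1$, and (\ref{eq:2b}) gives (\ref{eq:goal}). This completes the proof.
\end{proof}

\begin{remark}
The bound cannot be raised in general. For $n=2$ and $m=2g+1$ we have $b=g=\dim J$, whereas $H_{2g+2}(\Omega\SU(2),\ZZ)\neq0$.
\end{remark}

\end{document}
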